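# Spectral asymptotics for the Schrödinger operator with an arbitrarily degenerating analytic magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the eigenvalue asymptotics of the magnetic Schrödinger operator in any dimension for analytic fields, with no assumption on their rank or zeros. On a closed manifold with field intensity $\mu=h^{-\kappa}$ there are finitely many critical exponents $\kappa$. Between them, the number of negative eigenvalues is $\mu^\alpha h^{-\beta}$ times a polynomial in $\log\mu$ and $\log h$, up to a remainder smaller by a power of $h$. In $\mathbb R^d$, every operator with polynomial magnetic potential, nonnegative polynomial electric potential and discrete spectrum has asymptotics of the same kind. In both cases the principal part is the integrated density of states of a translation-invariant family of operators with polynomial fields.

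## 0 Introduction

### 0.0 Preface

We study the operator
$$\mathcal A=\sum_{j,k}P_jg^{jk}(x)P_k-V,\qquad P_j=hD_j-\mu A_j, \tag{0.1}$$
where $h\ll1$, $\mu\gg1$, and $F=dA$ is the magnetic field.

For $\mu h\lesssim1$ the principal part of its spectral asymptotics is the magnetic Weyl expression of Colin de Verdière [CV] and Demailly [De]. Ivrii [Iv1] obtained it with a sharp remainder for a generic degenerating field in dimension 4, and treated further classes of fields in [Iv2]. These proofs start from a normal form of $F$, which a general degeneration does not have.

When $\mu h\gg1$, even the principal part is a problem. The eigenvalues come from the vicinity of the zeros of $F$, and the magnetic Weyl expression may be wrong. The bottom of the spectrum was studied in [Mo, HM]. Asymptotics of the counting function are known when $F$ vanishes in a regular way on a submanifold; see [Iv2, MS].

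The same difficulty is classical for large eigenvalues of operators with polynomial potentials in $\mathbb R^d$. Following Fefferman [Fe], the order of magnitude of the counting function was found in [MN, Sh]. Exact non-Weyl asymptotics were found for special degenerations, beginning with [Ro, Si1]. Boyarchenko and Levendorskii [BL] conjectured formulas for the leading term for quasi-homogeneous fields, and proved them in a number of cases. As far as we know, the existence of a leading term for general polynomial potentials has remained open, even without a magnetic field.

Here we treat both problems for arbitrary degenerations.

### 0.1 Assumptions, notations and results

**Case (M).** Let $M$ be a closed connected real-analytic manifold of dimension $d\ge2$. The metric $g$, the potential $V>0$ and the closed 2-form $F\not\equiv0$ are analytic. The operator $\mathcal A$ is defined by the form $\int(|h\nabla u|^2-V|u|^2)\,dv_g$ on sections of any Hermitian line bundle with a connection of curvature $-i(\mu/h)F$. If $F$ is not exact, only those $\mu/h$ for which such a bundle exists are considered.

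Let $N^-$ be the number of negative eigenvalues of $\mathcal A$. Let $m$ be the largest order of vanishing of $F$, with $m=0$ if $F$ has no zeros. Put $\kappa=\log\mu/|\log h|$.

**Theorem 0.1.** *There are rational numbers $0=\kappa_0<\kappa_1<\dots<\kappa_s=m+1$ with the following property. For each $j$ there are rational $\alpha_j,\beta_j$ and a polynomial $Q_j$ such that, as $h\to0$ with $\kappa$ in a compact subset of $(\kappa_{j-1},\kappa_j)$,*
$$N^-=\mu^{\alpha_j}h^{-\beta_j}\Big(Q_j\big(\log\mu,|\log h|\big)+O(h^\delta)\Big) \tag{0.2}$$
*with some $\delta>0$. In this range $Q_j\asymp|\log h|^{\deg Q_j}$, and*
$$N^-\asymp h^{-d}\operatorname{vol}\{x:\ \mu h^{i+1}|\nabla^iF(x)|\le1,\ 0\le i\le m\}. \tag{0.3}$$
*If $\kappa\ge m+1+\epsilon$, then $N^-=0$ for small $h$.*

Let $\pm if_1,\dots,\pm if_r$ with $f_j>0$ be the nonzero eigenvalues of $F(x)$. Let $w_q$ be the volume of the unit ball in $\mathbb R^q$, where $q=d-2r$. The magnetic Weyl expression is
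$$\mathcal E^{\rm MW}(x)=w_q(2\pi h)^{r-d}\mu^rf_1\cdots f_r\sum_{k\in\mathbb Z_+^r}\Big(V-\mu h\sum_j(2k_j+1)f_j\Big)_+^{q/2}.$$

**Theorem 0.2.** *If $F$ has a zero, then for $\kappa$ in a compact subset of $(1,2)$*
$$N^-=\big(1+O(h^\delta)\big)\int_M\mathcal E^{\rm MW}\,dv_g .$$

**Case (R).** Let $H=(D-A)^2+V$ in $\mathbb R^d$, where $A_j$ and $V\ge0$ are real polynomials. Assume that
$$\partial_\xi F=0\ \text{ and }\ \partial_\xi V=0\quad\text{only for }\xi=0. \tag{0.4}$$
This is necessary for discreteness of the spectrum, since otherwise $H$ commutes with a one-parameter group of magnetic translations.

**Theorem 0.3.** *Under condition (0.4) the spectrum of $H$ is discrete. There are a rational $a$, a polynomial $Q\ne0$ and $\delta>0$ such that, as $E\to\infty$,*
$$\#\{\text{eigenvalues of }H\text{ below }E\}=E^{a/2}\big(Q(\log E)+O(E^{-\delta})\big). \tag{0.5}$$
*This number is comparable to $E^{d/2}\operatorname{vol}\{x:|\partial^\alpha F|+|\partial^\alpha V|\le E^{1+|\alpha|/2}\ \ \forall\alpha\}$.*

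To describe the principal part, let $\mathcal P$ be the space of pairs $p=(B,W)$, where $B$ is a closed 2-form and $W$ a function on $\mathbb R^d$, both polynomial of degree $\le n$. Let $\mathcal P_+=\{W\ge0\}$. Put $H_p=(D-A_p)^2+W$, where $A_p$ is the potential of $B$ in the radial gauge. For $p\in\mathcal P_+$ let $e_p(y,y',\tau)$ be the kernel of $1_{(-\infty,\tau)}(H_p)$.

- In case (M) take $n=m$. Let $x$ run over the bundle of orthonormal frames of the metric $Vg$, with the natural measure $dx$ projecting to the volume of $Vg$. Let $F_x$ be the Taylor polynomial of degree $n$ of $F$ in the normal coordinates defined by $x$, and put $p_x(y)=(\mu hF_x(hy),0)$. Let $N(\tau)$ be $N^-$ with $V$ replaced by $\tau V$.
- In case (R) let $n$ bound the degrees of $F$ and $V$. Put $h=E^{-1/2}$ and $p_x(y)=(h^2F(x+hy),h^2V(x+hy))$. Let $N(\tau)$ be the number of eigenvalues below $\tau E$.

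In both cases let $\nu_h$ be the image of $h^{-d}dx$ under $x\mapsto p_x$.

**Theorem 0.4.** *Consider case (R), or case (M) with $\mu=h^{-\kappa}$ for any fixed $\kappa\in(0,m+1]$. There are $a\in\mathbb R$ and an integer $b\ge0$ such that $h^a|\log h|^{-b}\nu_h$ converges vaguely to a nonzero translation-invariant measure $\nu$ on $\mathcal P_+$. Moreover,*
$$N(\tau)=h^{-a}|\log h|^b\big(\mathcal N(\tau)+o(1)\big),\qquad \mathcal N(\tau)=\int e_p(0,0,\tau)\,d\nu(p), \tag{0.6}$$
*at every continuity point $\tau>0$ of $\mathcal N$. In case (R), and in case (M) for $\kappa\notin\{\kappa_j\}$, the function $\mathcal N$ is a positive multiple of a power of $\tau$, so (0.6) holds for all $\tau>0$.*

**Remark 0.5.** (i) If $\nu$ is carried by constant $p$, then (0.6) is an average of magnetic Weyl expressions. This happens for $\kappa=1$, where (0.6) is the formula of [De]. In general $\nu$ is carried by non-constant fields.

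(ii) Describing the leading coefficient by a limit of dilated orbit measures is the idea of [BL], and limiting polynomial operators go back to [HN]. We use the dilations under which $H_p$ is homogeneous, and make no claim about the normalization in the conjectures of [BL]. Power-logarithmic Weyl laws for singular sub-Riemannian Laplacians on compact manifolds appear in [CHT].

(iii) We do not find the best exponent $\delta$. For the special fields of [Iv1, Iv2] the remainder estimates given there are much more precise.

(iv) Appendix A shows that logarithms occur, that the bound $\kappa<2$ in Theorem 0.2 cannot be raised, and that analyticity cannot be dropped.

### 0.2 Plan of the paper

In Section 1 we express the Riesz mean of the eigenvalues through the distribution of the jets $p_x$. In Section 2 we find the asymptotics of this distribution, with a remainder that is uniform in the test function. The uniformity allows us to localize on balls larger than $h$ by a power of $h^{-1}$.

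In Section 3 we prove Theorems 0.1 and 0.3. A change of the spectral parameter is a translation in the variables $(\log\mu,\log h)$, so regularity in these variables takes the place of a non-degeneracy condition. In Section 4 we calculate the principal part.

Appendix A contains examples and an extension to representations of nilpotent groups. The constants $C,c,\epsilon,\delta>0$ may change from line to line.

## 1 Localization

This section uses only smoothness of the data, and in case (M) the integer $n\ge0$ is arbitrary. We assume $0\le\tau\le\tau_0$, and constants may depend on $\tau_0$.

### 1.1 Model operators

Put $T_yp=p(\cdot+y)$ and $S_\tau p=\tau^{-1}p(\tau^{-1/2}\,\cdot)$. Up to a gauge transformation, $H_{T_yp}$ is a translate of $H_p$, and $H_{S_\tau p}$ is a dilate of $\tau^{-1}H_p$.

Let $|p|$ be the Euclidean norm in a basis of $\mathcal P$ consisting of homogeneous elements. For any $\tau\ge1$, $\Lambda\ge1$ and $|y|\le\Lambda$,
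$$\tau^{-(n+2)/2}|p|\le|S_\tau p|\le\tau^{-1}|p|,\qquad |p|\le C\Lambda^n|T_yp|. \tag{1.1}$$
Let $H_p^\Lambda$ be the Dirichlet realization of $H_p$ in $\Omega_\Lambda=\{|y|<\Lambda\}$, and put
$$\varrho_\Lambda(p,\tau)=|\Omega_\Lambda|^{-1}\operatorname{Tr}(\tau-H_p^\Lambda)_+ .$$
The first lemma is a known form of the uncertainty principle [Fe, HN].

**Lemma 1.1.** *If $p\in\mathcal P_+$ and $|p|\ge C\Lambda^n$, then $H_p^\Lambda\ge c\,(|p|\Lambda^{-n})^{2/(n+2)}$.*

*Proof.* For $p'\in\mathcal P_+$ with $|p'|=1$, consider the lowest Neumann eigenvalue of $H_{p'}$ in the unit ball. If it vanished, its eigenfunction would satisfy $(D-A_{p'})u=0$ and have constant modulus. This forces $B'=0$ and $W'=0$, a contradiction. By continuity and compactness the eigenvalue is at least $c$.

Let $y\in\Omega_\Lambda$. By (1.1) there is $t\ge|T_yp|^{2/(n+2)}\ge1$ with $|S_tT_yp|=1$. By scaling, the quadratic form of $H_p$ restricted to the ball of radius $t^{-1/2}$ about $y$ is at least $ct$ times the squared $L^2$ norm on that ball. By Besicovitch's theorem such balls cover $\Omega_\Lambda$ with bounded multiplicity. Summing and using (1.1) gives the claim. ∎

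**Lemma 1.2.** *Let $p\in\mathcal P_+$ and $\Lambda\ge1$.*

*(i) $H_p^\Lambda$ has at most $C|\Omega_\Lambda|$ eigenvalues below $\tau_0+1$, and none if $|p|\ge C\Lambda^n$.*

*(ii) If $p'\in\mathcal P$ and $|p'-p|\le\eta\Lambda^{-n-1}$ with $\eta$ small, then $|\varrho_\Lambda(p',\tau)-\varrho_\Lambda(p,\tau)|\le C\eta$. Both terms vanish if $|p|\ge C\Lambda^n$.*

*Proof.* The diamagnetic inequality gives $\operatorname{Tr}e^{-H_p^\Lambda}\le(4\pi)^{-d/2}|\Omega_\Lambda|$. Together with Lemma 1.1 this proves (i).

In (ii) we have $|A_{p'}-A_p|+|W'-W|\le C\eta$ on $\Omega_\Lambda$. Hence $\pm(H_{p'}^\Lambda-H_p^\Lambda)\le C\eta(H_p^\Lambda+1)$ as forms. Now apply the min-max principle and (i). ∎

### 1.2 Reduction to the model operators

Put $L=(\log\mu,|\log h|)$ in case (M) and $L=|\log h|$ in case (R). We now write $p_{x,L}$, $\nu_L$, $N_L(\tau)$.

The function $N_L(\tau)$ counts the eigenvalues below $\tau$ of an operator $\mathsf H\ge0$. In case (R), $\mathsf H=h^2H$. In case (M), $\mathsf H$ is the operator of the form $\int|h\nabla u|_{Vg}^2\,dw$ in $L^2(dw)$, where $dw=V\,dv_g$. From now on, distances and volumes on $M$ refer to the metric $Vg$. Put
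$$\mathcal R_L(\tau)=\int_0^\tau N_L(t)\,dt=\sup_{0\le\gamma\le1}\operatorname{Tr}(\tau-\mathsf H)\gamma .$$

Let $v=(-\frac12,\frac12)$ in case (M) and $v=\frac12$ in case (R), and put $L^\tau=L+v\log\tau$. In case (M) this shift preserves $\mu/h$. Directly from the definitions,
$$N_L(\tau)=N_{L^\tau}(1),\qquad \mathcal R_L(\tau)=\tau\mathcal R_{L^\tau}(1),\qquad \nu_{L^\tau}=\tau^{d/2}(S_\tau)_*\nu_L. \tag{1.2}$$

**Proposition 1.3.** *Let $\Lambda\ge\Lambda_0$, with $\Lambda_0$ large. In case (M) assume that*
$$h\Lambda^2+\mu h^{n+2}\Lambda^{n+3}\le1. \tag{1.3}$$
*Then*
$$\big|\mathcal R_L(\tau)-\nu_L\big(\varrho_\Lambda(\cdot,\tau)\big)\big|\le C\Lambda^{-1/2}\,\nu_L(|p|\le C). \tag{1.4}$$
*Moreover, if $h$ and (in case (M)) $\mu h^{n+2}$ are small, then*
$$c\,\nu_L(|p|\le\epsilon)\le N_L(1),\qquad N_L(\tau)\le C\,\nu_L(|p|\le C). \tag{1.5}$$

*Proof.* We use the standard sliding localization. Let $\mathsf H^x$ be the Dirichlet realization of $\mathsf H$ in the ball $U_x$ of radius $h\Lambda$ about $x$. This ball has volume $h^d|\Omega_\Lambda|(1+O(\Lambda^{-1}))$.

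*Lower bound.* Let $\gamma_x$ be the spectral projector of $\mathsf H^x$ below $\tau$, extended by zero. Since $0\le\gamma_x\le1_{U_x}$, the operator
$$\gamma=\big(\sup_x\operatorname{vol}U_x\big)^{-1}\int\gamma_x\,dx$$
satisfies $0\le\gamma\le1$. Using it as a trial operator, we get
$$\mathcal R_L(\tau)\ge\frac{1-C\Lambda^{-1}}{h^d|\Omega_\Lambda|}\int\operatorname{Tr}(\tau-\mathsf H^x)_+\,dx. \tag{1.6}$$

*Upper bound.* Choose $0\le\chi\le1$, equal to $1$ on $[0,\Lambda-\Lambda^{1/2}]$ and supported in $[0,\Lambda)$, with $|\chi'|\le2\Lambda^{-1/2}$. Put
$$\tilde\chi_x=\chi\big(\operatorname{dist}(x,\cdot)/h\big),\qquad Z=\int\tilde\chi_x^2\,dx,\qquad \chi_x=Z^{-1/2}\tilde\chi_x .$$
Then $Z=h^d|\Omega_\Lambda|(1+O(\Lambda^{-1/2}))$ and $\int\chi_x^2\,dx=1$. Also
$$\int|h\nabla\chi_x|^2dx\le Z^{-1}\int|h\nabla\tilde\chi_x|^2dx\le C\Lambda^{-1}.$$
The IMS localization formula gives $\mathsf H\ge\int\chi_x(\mathsf H^x-C\Lambda^{-1})\chi_x\,dx$. For every trial operator $\gamma$ we have $0\le\chi_x\gamma\chi_x\le(\inf Z)^{-1}$. Therefore
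$$\mathcal R_L(\tau)\le\frac{1+C\Lambda^{-1/2}}{h^d|\Omega_\Lambda|}\int\operatorname{Tr}(\tau+C\Lambda^{-1}-\mathsf H^x)_+\,dx. \tag{1.7}$$

*Comparison with the model.* In case (R), $\mathsf H^x$ is unitarily equivalent to $H^\Lambda_p$ with $p=p_{x,L}$.

In case (M), use normal coordinates $hy$ and the radial gauge. On $\Omega_\Lambda$ the metric and the density are constant up to factors $1+O(h\Lambda)$. The vector potential differs from $A_p$ by $O(\mu h^{n+2}\Lambda^{n+2})$. By (1.3) both errors are $O(\Lambda^{-1})$. Hence the eigenvalues of $\mathsf H^x$ and $H_p^\Lambda$ in any bounded interval differ by $O(\Lambda^{-1})$.

Thus (1.6) and (1.7) place $\mathcal R_L(\tau)$ between the two numbers
$$(1\pm C\Lambda^{-1/2})\;\nu_L\big(\varrho_\Lambda(\cdot,\tau\pm C\Lambda^{-1})\big). \tag{1.8}$$

Take first a fixed large $\Lambda$. Then $\varrho_\Lambda(p,\frac12)\ge c$ for $|p|\le\epsilon$. Since $\mathcal R_L(1)\le N_L(1)$ and $N_L(\tau)\le\mathcal R_L(\tau+1)$, Lemma 1.2(i) gives (1.5).

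For general $\Lambda$, (1.8) places $\nu_L(\varrho_\Lambda(\cdot,\tau))$ between $(1\pm C\Lambda^{-1/2})\mathcal R_L(\tau\pm C\Lambda^{-1})$. As $\mathcal R_L'=N_L$, estimate (1.4) follows from (1.5). ∎

## 2 Distribution of the jets

### 2.1 Volumes

Let $q:X\to\mathbb R^N$ be a map of one of two kinds:

- an analytic map on a compact analytic manifold with a positive smooth density $dx$;
- a proper polynomial map on a Euclidean space with Lebesgue measure $dx$.

Let $\ell_1,\dots,\ell_N$ be linear forms on $\mathbb R^1$ or $\mathbb R^2$. Let $\omega_L$ be the image of $dx$ under $x\mapsto(e^{\ell_i(L)}q_i(x))_i$. We write $\|\varphi\|_K$ for a Schwartz seminorm of sufficiently high order $K$.

**Proposition 2.1.** *Remove from the $L$-space the zero sets of finitely many suitable nonzero forms, each a rational combination of the $\ell_i$. In each remaining open cone $\Gamma$ one of the following alternatives holds. All estimates are for large $L$ in a closed cone $\Gamma'\subset\Gamma\cup\{0\}$.*

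*(a) For each $\rho$ we have $\omega_L(|p|\le\rho)=0$ once $L$ is large enough.*

*(b) There are a rational combination $\sigma$ of the $\ell_i$, an integer $b\ge0$ and a number $\rho_0$ such that*
$$\omega_L(|p|\le\rho)\le C\rho^Ce^{\sigma(L)}|L|^b\quad(\rho\ge1),\qquad \omega_L(|p|\le\rho_0)\ge c\,e^{\sigma(L)}|L|^b. \tag{2.1}$$
*Further, for every Schwartz function $\varphi$ and every large $R$ there is a polynomial $Q$ of degree $\le b$ with*
$$\big|e^{-\sigma(L)}\omega_L(\varphi)-Q(L)\big|\le C|L|^be^{-\delta R}\|\varphi\|_K\qquad(|L|\ge R). \tag{2.2}$$
*The constants do not depend on $\varphi$ or $R$.*

*Proof.* **Step 1: monomial form.** As in [At], we use Hironaka's resolution of singularities (see [BM]) in the following form. Given finitely many meromorphic functions on a compact analytic manifold, there is a compact analytic modification, bijective off null sets, with the following property. In suitable local coordinates, the Jacobian and each function that is not identically zero equal a monomial times a nonvanishing factor.

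In the polynomial case we apply this on projective space, and include the equation of the hyperplane at infinity. Take a finite partition of unity and split each chart into orthants. We obtain finitely many cubes $(0,1]^k$ in which
$$q_i=u_i(z)z^{\alpha_i},\qquad dx=u(z)z^\beta\frac{dz}{z_1\cdots z_k},\qquad \alpha_i,\beta\in\mathbb Z^k .$$
Here $u_i$ and $u$ are smooth and nonvanishing on the closed cube. The cutoff $\psi$ of the partition is smooth on the closed cube and vanishes near the faces $z_j=1$. Coordinates $q_i$ that vanish identically are omitted.

The contribution of one cube to $\omega_L(\varphi)$ is
$$\int\Phi\big(z,(e^{\ell_i(L)}z^{\alpha_i})_i\big)\,z^\beta\frac{dz}{z_1\cdots z_k},\qquad \Phi(z,t)=\psi(z)u(z)\,\varphi\big((u_i(z)t_i)_i\big).$$
The function $\Phi$ is smooth and rapidly decreasing on a closed orthant, with seminorms controlled by those of $\varphi$. Let $\Phi'$ be its mixed derivative of first order in every variable. Then $\Phi(w)=\pm\int_{\xi\ge w}\Phi'(\xi)\,d\xi$.

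Substitute $z_j=e^{-\zeta_j}$ and write $\xi=(\xi',\xi'')$, where $\xi'$ corresponds to $z$. The contribution becomes
$$\pm\int_{\xi>0}\Phi'(\xi)\,G(\xi,L)\,d\xi, \tag{2.3}$$
where $G(\xi,L)$ is the integral of $e^{-\beta\cdot\zeta}$ over the polyhedron
$$\big\{\zeta\ge0:\ -\zeta_j\le\log\xi'_j,\quad -\alpha_i\cdot\zeta\le\log\xi''_i-\ell_i(L)\big\}.$$

Since the factors $u_i,u$ are bounded and bounded away from zero,
$$G(\xi,L)\le C\omega_L(|p|\le C|\xi|),\qquad \omega_L(|p|\le\rho)\le C\sum_{\rm cubes}G(\xi,L), \tag{2.4}$$
the second inequality holding when $\rho\ge1$ and all entries of $\xi$ exceed $C\rho$. In particular $G$ is finite. It is increasing in $\xi$. By Prékopa's theorem [Pr] that marginals of log-concave functions are log-concave, $G$ is log-concave in $L$.

**Step 2: the form of $G$.** Regard $G$ as a function of the vector $Y$ of right-hand sides of the inequalities. We claim that there are finitely many rational hyperplanes through the origin ("walls") such that, on each remaining chamber, $G$ is a finite sum of polynomials times exponentials of rational linear forms.

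The integrand has this property as a function of $(\zeta,Y)$, and integration in one variable $\zeta_j$ preserves it. Indeed, the walls that involve $\zeta_j$ have the form $\zeta_j=\lambda_i$, with $\lambda_i$ linear in the other variables. After adding the walls $\lambda_i=\lambda_{i'}$, the order of the $\lambda_i$ is fixed on each chamber. The integral is then a sum of differences of primitives, which are of the same type. Convergence forces the terms on the unbounded interval to decay, so infinity contributes nothing. This proves the claim.

In particular, $G\le Ce^{C|Y|}$. This extends to the walls by monotonicity.

**Step 3: the cones.** Each wall has an equation $\lambda(\log\xi)=\lambda'(L)$, with $\lambda'$ a rational combination of the $\ell_i$. Remove from the $L$-space the zero sets of all $\lambda'\not\equiv0$. Remove also the sets where two distinct exponents from Step 2, regarded as forms in $L$, coincide. Do this for all cubes, and let $\Gamma$ be one of the remaining cones.

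Call $\xi$ generic if it lies on none of the walls with $\lambda'\equiv0$. For generic $\xi$ and $L\in\Gamma'$ with $|\log\xi|\le\epsilon|L|$, the chamber depends only on $\xi$ and $\Gamma$. Hence
$$G(\xi,L)=\sum_{\sigma'}e^{\sigma'(L)}Q_{\sigma'}(\xi,L).$$
The finitely many forms $\sigma'$ are strictly ordered on $\Gamma$. The $Q_{\sigma'}$ are polynomials in $L$ of bounded degree, with coefficients $O(e^{C|\log\xi|})$.

If all $Q_{\sigma'}$ vanish, for all cubes and all generic $\xi$, then (2.4) gives alternative (a). Otherwise let $\sigma$ be the largest form that occurs with a nonzero polynomial. Let $b$ be the largest degree of $Q_\sigma(\xi,\cdot)$ over all cubes and generic $\xi$. Then
$$e^{-\sigma(L)}G(\xi,L)=Q_\sigma(\xi,L)+O\big(e^{-\delta|L|+C|\log\xi|}\big),\qquad|\log\xi|\le\epsilon|L|. \tag{2.5}$$

**Step 4: estimates.** For the upper bound in (2.1), use (2.4) with a generic $\xi$ whose entries are comparable to $\rho$. If $|\log\xi|\le\epsilon|L|$, apply (2.5). Otherwise $e^{|L|}\le C\rho^C$, and the bound $G\le Ce^{C|Y|}$ suffices.

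For the lower bound, choose a cube and a generic $\xi$ for which $Q_\sigma$ has degree $b$. On $\Gamma$, its homogeneous part of degree $b$ equals
$$\lim_{t\to\infty}t^{-b}e^{-\sigma(tL)}G(\xi,tL),$$
so it is nonnegative and log-concave. The set where it is positive is therefore convex. This set is also dense, because the polynomial is nonzero. Hence it is all of $\Gamma$, and (2.4) gives the lower bound.

Finally, split (2.3) at $|\log\xi|=\epsilon'R$, with $\epsilon'$ small. In the inner part, (2.5) gives a polynomial of degree $\le b$ and an error $O(e^{-\delta R}\|\varphi\|_K)$, after division by $e^{\sigma(L)}$. In the outer part, (2.4) and (2.1) give $G\le C(1+|\xi|)^Ce^{\sigma(L)}|L|^b$. There some entry of $\xi$ is exponentially small or exponentially large in $R$, so
$$\int_{|\log\xi|>\epsilon'R}|\Phi'(\xi)|(1+|\xi|)^C\,d\xi\le Ce^{-\delta R}\|\varphi\|_K.$$
This proves (2.2). ∎

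### 2.2 Gluing polynomials

**Lemma 2.2.** *Let $\Gamma'$ be a closed cone with nonempty interior. Let $\mathcal L\subset\Gamma'$ meet every unit ball that lies in $\Gamma'$ far enough from the origin. Let $u$ be a function on $\mathcal L$. Suppose that for every large $R$ there is a polynomial $Q_R$ of degree $\le b$ such that*
$$|u-Q_R|\le Ce^{-\delta R}\quad\text{on }\ \mathcal L\cap\{R\le|L|\le4R\}.$$
*Then $u=Q+O(e^{-\delta|L|/2})$ for a single polynomial $Q$ of degree $\le b$.*

*Proof.* We have $Q_{2R}-Q_R=O(e^{-\delta R})$ on $\mathcal L\cap\{2R\le|L|\le4R\}$. After division by $R$, this set is $R^{-1}$-dense in a fixed ball. By equivalence of norms on polynomials of degree $\le b$, the same bound holds for all $|L|\le4R$. Summing over $R=2^j$ proves the lemma. ∎

**Corollary 2.3.** *If $L=t>0$ is one-dimensional and alternative (b) holds, then $e^{-\sigma(t)}t^{-b}\omega_t$ converges, on Schwartz functions and vaguely, to a nonzero measure $\nu$ with $\nu(|p|\le\rho)\le C\rho^C$ for $\rho\ge1$.*

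*Proof.* For fixed $\varphi$, (2.2) and Lemma 2.2 show that $e^{-\sigma(t)}\omega_t(\varphi)$ is a polynomial of degree $\le b$ plus $o(1)$. So the limit exists. It is positive, and the remaining properties follow from (2.1). ∎

## 3 Estimates

### 3.1 The regimes

In case (M), the unscaled jet $x\mapsto F_x$ is an analytic map on the compact frame bundle. A coordinate of degree $j$ is multiplied by $e^{\ell(L)}=\mu h^{j+1}$.

In case (R), the map $x\mapsto T_xf$ with $f=(F,V)$ is polynomial, and a coordinate of degree $j$ is multiplied by $h^{j+2}$. This map is proper. Indeed, suppose that $T_{x_i}f$ is bounded, and let $f_n$ be the top homogeneous part of $f$. The terms of degree $n-1$ show that $\partial_{x_i}f_n$ is bounded. So, after a bounded change of the $x_i$, we may assume that $\partial_{x_i}f_n=0$. Then $T_{x_i}(f-f_n)$ is bounded, and we repeat the argument inside the subspace $\{\xi:\partial_\xi f_n=0\}$. In the end (0.4) shows that the $x_i$ are bounded. By (1.5), properness also implies that the spectrum is discrete.

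Thus Proposition 2.1 applies in both cases. We have $\nu_L=h^{-d}\omega_L$, and we absorb the factor $h^{-d}$ into $e^{\sigma(L)}$. All forms involved have rational coefficients. In case (R), alternative (b) clearly holds.

In case (M) take $n=m$, and add the rays $\kappa=0$, $m+1$, $m+2$ to the boundaries of the cones. Within distance $h$ of a point where $F$ vanishes to order $m$, we have $|p_{x,L}|\le C\mu h^{m+1}$. So alternative (b) holds for $0<\kappa\le m+1$.

On the other hand, $|p_{x,L}|\ge c\mu h^{m+1}$ everywhere. By (1.5), $N^-=0$ for small $h$ if $m+1<\kappa<m+2$. Since $N^-$ is monotone in $h$ at fixed $\mu/h$, this extends to all larger $\kappa$.

Now fix a cone $\Gamma$ with alternative (b), lying in $\{0<\kappa<n+2\}$ in case (M). Work in a closed subcone $\Gamma'$ with nonempty interior.

By (1.1) and (1.2), for each $\rho>0$ there is a fixed $\tau$ such that $\nu_L(|p|\le\rho)\ge\nu_{L^{1/\tau}}(|p|\le\rho_0)$. Together with (2.1) and (1.5), this gives, for each fixed $\rho>0$,
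$$N_L(1)\asymp\nu_L(|p|\le\rho)\asymp e^{\sigma(L)}|L|^b. \tag{3.1}$$
This proves (0.3) and the last assertion of Theorem 0.3.

### 3.2 The Riesz mean

**Proposition 3.1.** *There is a polynomial $Q^0$ of degree $\le b$ such that, in $\Gamma'$,*
$$\mathcal R_L(1)=e^{\sigma(L)}\big(Q^0(L)+O(e^{-\delta|L|})\big). \tag{3.2}$$

*Proof.* Let $R\le|L|\le4R$ and put $\Lambda=e^{\epsilon R}$. For small $\epsilon$, condition (1.3) holds.

Let $\eta$ be small. Restrict $\varrho_\Lambda(\cdot,1)$ to the $\eta\Lambda^{-n-1}$-neighborhood of $\mathcal P_+$, and mollify it at the scale $\eta\Lambda^{-n-1}$. By Lemma 1.2 we obtain a smooth function $\varphi$, supported in $\{|p|\le C\Lambda^n\}$, such that
$$|\varphi-\varrho_\Lambda(\cdot,1)|\le C\eta\ \text{ on }\mathcal P_+,\qquad \|\varphi\|_K\le C(\Lambda/\eta)^C .$$
It does not depend on $L$ within the shell $R\le|L|\le4R$. By (1.4) and (2.1),
$$|\mathcal R_L(1)-\nu_L(\varphi)|\le C\big(\Lambda^{-1/2}+\eta\Lambda^{C_1}\big)e^{\sigma(L)}|L|^b .$$

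Take $\eta=\Lambda^{-C_1-1}$ and apply (2.2) to $\varphi$. We obtain a polynomial $Q_R$ of degree $\le b$ with
$$\big|e^{-\sigma(L)}\mathcal R_L(1)-Q_R(L)\big|\le CR^b\big(\Lambda^{-1/2}+\Lambda^{C_2}e^{-\delta R}\big).$$
Here $C_2$ and $\delta$ do not depend on $\epsilon$. For $\epsilon$ small enough, the right-hand side is exponentially small in $R$.

It remains to apply Lemma 2.2. In case (M), the admissible values of $\mu/h$ include all positive integer multiples of any one of them, so the set $\mathcal L$ of admissible $L$ is dense enough. The polynomials $Q_R$ and all the constants are independent of the choice of the bundle. ∎

### 3.3 The counting function

Apply (3.2) in a slightly larger cone. By (1.2), for $\frac12\le\tau\le2$,
$$\mathcal R_L(\tau)=\Psi(\tau)+O\big(e^{\sigma(L)-\delta|L|}\big),\qquad \Psi(\tau)=\tau e^{\sigma(L^\tau)}Q^0(L^\tau). \tag{3.3}$$
Also $\Psi''=O(e^{\sigma(L)}|L|^b)$. Since $N_L$ is monotone,
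$$\frac{\mathcal R_L(1)-\mathcal R_L(1-\eta)}\eta\le N_L(1)\le\frac{\mathcal R_L(1+\eta)-\mathcal R_L(1)}\eta .$$
Taking $\eta=e^{-\delta|L|/2}$, we arrive at
$$N_L(1)=e^{\sigma(L)}\big(Q(L)+O(e^{-\delta|L|/3})\big),\qquad Q=(1+\sigma(v))Q^0+\partial_vQ^0. \tag{3.4}$$
By (3.1), $Q\asymp|L|^b$ in $\Gamma'$. The polynomial $Q$ is determined by these asymptotics, so it does not depend on $\Gamma'$.

This proves Theorems 0.1 and 0.3. ∎

## 4 Calculations

### 4.1 The infinite volume limit

**Lemma 4.1.** *Let $\nu$ be a translation-invariant measure on $\mathcal P_+$ with $\nu(|p|\le\rho)\le C\rho^C$ for $\rho\ge1$. Then $\mathcal N(\tau)=\int e_p(0,0,\tau)\,d\nu$ is finite, and*
$$\lim_{\Lambda\to\infty}\nu\big(\varrho_\Lambda(\cdot,\tau)\big)=\int_0^\tau\mathcal N(t)\,dt .$$

*Proof.* Fix $t>0$. Let $K^\Omega(p)$ be the value at $(0,0)$ of the Dirichlet heat kernel of $H_p$ at time $t$, in a convex domain $\Omega\ni0$.

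The Feynman–Kac–Itô formula [Si2] writes this kernel as $(4\pi t)^{-d/2}$ times the expectation of a quantity of modulus $\le1$, taken over Brownian loops that stay in $\Omega$. Estimating the probability of leaving $\Omega_\rho$, we get
$$|K^\Omega(p)-K^{\Omega\cap\Omega_\rho}(p)|\le C_te^{-\rho^2/C_t}. \tag{4.1}$$
By the semigroup property, $K^{\Omega\cap\Omega_\rho}(p)\le C_te^{-tE_0/2}$, where $E_0$ is the lowest eigenvalue of $H_p^\rho$. Take $\rho=|p|^{1/(2n+2)}$ and use Lemma 1.1. It follows that $K^\Omega(p)$ decreases faster than any power of $|p|$, uniformly in $\Omega$.

By translation invariance,
$$|\Omega_\Lambda|^{-1}\int\operatorname{Tr}e^{-tH_p^\Lambda}\,d\nu=|\Omega_\Lambda|^{-1}\int_{\Omega_\Lambda}\int K^{\Omega_\Lambda-y}(p)\,d\nu(p)\,dy .$$
By (4.1) and dominated convergence, this tends to
$$\int K^{\mathbb R^d}(p)\,d\nu=\int e^{-t\tau}\,d\mathcal N(\tau)<\infty .$$
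The continuity theorem for Laplace transforms completes the proof. ∎

### 4.2 Proof of Theorem 0.4

Apply Proposition 2.1 with the single parameter $|\log h|$. Alternative (b) holds by Section 3.1, and Corollary 2.3 gives $a$, $b$ and $\nu$.

In case (R) we have $T_yp_{x,L}=p_{x+hy,L}$, so $\nu$ is translation-invariant.

In case (M), let $x'$ be the frame obtained from $x$ by parallel transport for time $h$ along the geodesic with initial velocity $y$. The map $x\mapsto x'$ preserves $dx$. On bounded sets, the rescaled normal coordinates at $x$ and $x'$ differ by the translation by $y$, up to $O(h)$ in $C^{n+1}$. Hence
$$p_{x',L}=T_yp_{x,L}+O\big(h|p_{x,L}|+\mu h^{n+2}\big),$$
and similarly for the inverse map. Since $\mu h^{n+2}\to0$, the limit $\nu$ is again translation-invariant.

For fixed $\Lambda$, the function $\varrho_\Lambda(\cdot,\tau)$ is continuous and compactly supported on $\mathcal P_+$. In (1.4), let $h\to0$ and then $\Lambda\to\infty$. By Lemma 4.1,
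$$h^a|\log h|^{-b}\,\mathcal R_L(\tau)\to\int_0^\tau\mathcal N(t)\,dt .$$
These functions are convex in $\tau$, so their derivatives converge at the continuity points of $\mathcal N$. This is (0.6).

In case (R), or for non-critical $\kappa$, formulas (1.2), (3.1) and (3.4) show that $h^a|\log h|^{-b}N_L(\tau)\to c\,\tau^{\sigma(v)}$ with $c>0$, for every $\tau>0$. Since $\mathcal N$ is monotone, $\mathcal N(\tau)=c\,\tau^{\sigma(v)}$. ∎

### 4.3 Proof of Theorem 0.2

For $\kappa<2$ we may take $n=0$ in Sections 1–3. Then every $\ell_i$ equals $\log(\mu h)$, so the range $1<\kappa<2$ lies in a single cone. Alternative (b) holds there, because $F$ has a zero. Hence (3.3) and (3.4) hold in this range.

For constant $p$ put $\varrho_\infty(p,\tau)=\int_0^\tau e_p(0,0,t)\,dt$. Lemma 4.1, applied to the Dirac mass at $p$, shows that $\varrho_{\Lambda'}\to\varrho_\infty$ as $\Lambda'\to\infty$.

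Apply the arguments for (1.6) and (1.7) to $H_p^{\Lambda'}$, using balls of radius $\Lambda$ centered in $\Omega_{\Lambda'-\Lambda}$ and in $\Omega_{\Lambda'+\Lambda}$ respectively. Letting $\Lambda'\to\infty$, we obtain
$$\varrho_\Lambda(p,\tau)\le\varrho_\infty(p,\tau)\le(1+C\Lambda^{-1/2})\,\varrho_\Lambda(p,\tau+C\Lambda^{-1}).$$
By Lemma 1.2(i), $|\varrho_\infty-\varrho_\Lambda|\le C\Lambda^{-1/2}1_{\{|p|\le C\}}$.

Now (1.4) with $\Lambda=h^{-\epsilon}$ shows that the convex function $\tau\mapsto\nu_L(\varrho_\infty(\cdot,\tau))$ also satisfies (3.3). By the Landau formula for a constant field, its left derivative at $\tau=1$ is $\int\mathcal E^{\rm MW}dv_g$. The argument of Section 3.3 shows that this integral also has the asymptotics (3.4). ∎

## A Additional results

### A.1 Examples

**A crossing of zero lines.** Let $M=(\mathbb R/2\pi\mathbb Z)^2$ be flat, with $V=1$ and $F=f\,dx_1\wedge dx_2$, where $f=\sin x_1\sin x_2$. For $1<\kappa<3$, the jet $p_x$ is bounded exactly when $B=\mu hf(x)$ and $\mu h^2\nabla f(x)$ are bounded.

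Near each of the four crossings use the coordinates $s_j=\sin x_j$. The second condition then reads $|s|\lesssim\rho=\min(1,(\mu h^2)^{-1})$. The area of $\{B\in dB,\ |s_j|\le\rho\}$ is
$$2(\mu h)^{-1}\log(\mu h\rho^2/|B|)\,dB .$$
For fixed $\epsilon$, the part $|s|\ge\epsilon\rho$ contributes no logarithm. So $\nu$ is carried by constant fields and is a multiple of $dB$. We have
$$\int_{\mathbb R}\frac{|B|}{2\pi}\,\#\{k\ge0:(2k+1)|B|<1\}\,dB=\frac\pi{16},$$
and Theorem 0.4 gives
$$N^-\sim\frac\pi2\,\min(\kappa-1,\,3-\kappa)\,\mu^{-1}h^{-3}|\log h| .$$
The magnetic Weyl integral has the factor $\kappa-1$ in place of the minimum. It is therefore wrong for every $\kappa\in(2,3)$.

**Non-constant limit fields.** In case (R) let $F=x_1x_2^2\,dx_1\wedge dx_2$ and $V=0$. Put $x_1=h^{-4}s$ and $x_2=ht$. Then $h^5\nu_h$ tends to the image of $ds\,dt$ under $(s,t)\mapsto s(y_2+t)^2\,dy_1\wedge dy_2$. The counting function is thus asymptotic to
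$$\frac{E^{5/2}}{2\pi}\iint\#\big\{\text{eigenvalues of }D_y^2+(\xi-sy^3/3)^2\text{ below }1\big\}\,d\xi\,ds .$$

### A.2 Analyticity cannot be dropped

On the same torus take $V=1$ and the smooth field
$$F=\big(\sin^2(x_2/2)+e^{-1/|\sin(x_1/2)|}\big)\,dx_1\wedge dx_2 ,$$
which vanishes only at one point, to second order. For $1<\kappa<2$, estimate (1.5) with $n=0$ gives
$$N^-\asymp h^{-2}(\mu h)^{-1/2}|\log h|^{-1}.$$
This is not of the form (0.2).

### A.3 Representations of nilpotent groups

Section 2 also yields exact asymptotics in the setting of [LMN], where two-sided estimates were obtained for sub-Laplacians.

**Theorem A.1.** *Let $\mathsf R$ be a positive Rockland operator on a graded nilpotent Lie group $G$, and let $\pi$ be an infinite-dimensional irreducible unitary representation. Then the counting function of $\pi(\mathsf R)$ has the form (0.5), with $Q\ne0$.*

*Proof.* We use two known facts.

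- For $f\in\mathcal S(\mathbb R)$, the convolution kernel $k_f$ of $f(\mathsf R)$ lies in $\mathcal S(G)$ and depends continuously on $f$, and $f(\pi(\mathsf R))=\pi(k_f)$ [Hu, FR].
- We have $\operatorname{Tr}\pi(k)=\int\hat k(q(x))\,dx$, where $\hat k$ is the Fourier transform of $k\circ\exp$, and $q$ is a proper polynomial parametrization of a coadjoint orbit by a Euclidean space [CG].

Let $s$ be the homogeneous degree of $\mathsf R$, and put $\ell_i(t)=-w_it$, where the $w_i$ are the weights of the dilations. Then
$$\operatorname{Tr}f\big(e^{-st}\pi(\mathsf R)\big)=\omega_t(\hat k_f).$$
Alternative (b) holds with $\sigma(t)$ a positive multiple of $t$, because $q$ grows at most polynomially.

Put $\eta=e^{-\epsilon R}$. Take $0\le f\le1$, equal to $1$ on $[0,1]$ and to $0$ beyond $1+\eta$, with seminorms polynomial in $\eta^{-1}$. Put $S(t)=\omega_t(\hat k_f)$. The number of eigenvalues below $e^{st}$ lies between $S(t-\eta)$ and $S(t)$.

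Comparison with a fixed $f$ gives $S(t)\le Ce^{\sigma(t)}t^b$. By (2.2), for small $\epsilon$ the function $e^{-\sigma}S$ is exponentially close on $[R/2,4R]$ to a polynomial of degree $\le b$. This polynomial is $O(R^b)$ there, and hence so is its derivative. Thus $e^{-\sigma(t)}(S(t)-S(t-\eta))$ is exponentially small, and Lemma 2.2 gives (0.5).

It remains to show that $Q\neq0$. With $\nu$ from Corollary 2.3, the functional $T(k)=\nu(\hat k)$ is nonzero. It is also positive, being a limit of positive traces. If $Q=0$, then $T$ vanishes on all heat kernels $k_u=k_{u/2}^**k_{u/2}$, $u>0$. By the Cauchy–Schwarz inequality, $T(k_u*\phi)=0$ for all $\phi\in\mathcal S(G)$. Letting $u\to0$ gives $T=0$, a contradiction. ∎
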